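\documentclass[reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\esssup}{ess\,sup}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\title[Sharp length estimates for paths of subharmonic functions]{Sharp length
estimates for paths of subharmonic functions in Euclidean and metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a subharmonic function $u$ on the unit ball of $\R^n$, with $0\le u<1$ and
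$u(0)=\eps>0$, is positive along a curve from the origin to the unit sphere of length at most
$C(1+\frac1n\log\frac1\eps)^{1-1/n}$, and that this is optimal for all $n\ge2$ and all $\eps$, up to
the absolute constant $C$. This solves a problem of John Lewis. The upper bound extends to
nonlinear subsolutions in doubling metric measure spaces supporting a Poincar\'e inequality, and it
leads to a Lewis--Rossi--Weitsman theorem for quasiregular mappings.
\end{abstract}

\maketitle

\noindent{\small Mathematics Subject Classification (2020): Primary: 31B05; Secondary: 31E05,
31C45, 30C65.}

\section{Introduction}

Consider a subharmonic function $u$ on the unit ball of $\R^n$, $n\ge 2$, with $0\le u<1$ and
$u(0)=\eps>0$. By the maximum principle the set $\{u>0\}$ is not confined to a compact part of
the ball, and one may ask how far it is necessary to travel within this set in order to get out.
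An \emph{exit curve} of an open set $\Om$ from a point $x_0\in\Om$ is a rectifiable curve
$\gamma:[0,1]\to\overline\Om$ with $\gamma(0)=x_0$, $\gamma([0,1))\subset\Om$ and
$\gamma(1)\in\partial\Om$. We say that an inequality holds \emph{along} $\gamma$ if it holds on
$\gamma([0,1))$. Writing $\ell(\gamma)$ for length, we set
\begin{equation}\label{eq:fn}
f_n(\eps):=\sup_u\,\inf\bigl\{\ell(\gamma)\,:\,\gamma\text{ is an exit curve of $B(0,1)$ from $0$
along which }u>0\bigr\},
\end{equation}
where the supremum is over all $u$ as above and $\inf\emptyset=\infty$.

Since $u$ is merely upper semicontinuous, the set $\{u>0\}$ need not be open, and finding any
curve in it is already a delicate matter. Qualitative results of this kind are due to Hornblower and
Thomas~\cite{HT} in the plane, and to Fuglede~\cite{Fuglede} and Carleson~\cite{Carleson} in space.
Length estimates matter, for instance, when one studies the growth of subharmonic functions along paths to
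infinity, as in~\cite{LRW}.

This paper concerns a question of J.~L.~Lewis, Problem~3.26 in the collection of Hayman and
Lingham~\cite{HL}. It asks, for each $n\ge4$, for a continuous function of $\eps$ which bounds the
length of some curve as in~\eqref{eq:fn}. As recorded there, Davis and Lewis~\cite{DL} obtained such
bounds for $n=2$ and $n=3$, and the update to the problem reports a further planar estimate of
Wu~\cite{Wu}. We are not aware of an earlier proof that $f_n$ is finite for $n\ge4$. We solve the
problem in all dimensions, and we determine the best bound up to a factor which depends neither on
$\eps$ nor on $n$.

\begin{theorem}\label{thm:euclidean}
There is an absolute constant $C\ge1$ such that for all $n\ge2$ and $0<\eps<1$,
\[
\frac1C\Bigl(1+\frac1n\log\frac1\eps\Bigr)^{1-\frac1n}\le f_n(\eps)
\le C\Bigl(1+\frac1n\log\frac1\eps\Bigr)^{1-\frac1n}.
\]
Moreover, for each $u$ as above there is an exit curve from $0$, with length at most the right-hand
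side, along which $u\ge\eps/2$.
\end{theorem}

We claim no priority in the planar case, and we do not attempt to find the best constants. The upper
bound is a special case of a result which needs neither linearity nor Euclidean structure.

Let $1<p<\infty$, let $\Lambda\ge1$, and let $\Om$ be an open subset of a metric measure space
$(X,d,\mu)$. We denote by $g_f$ the minimal $p$-weak upper gradient of $f$, which in $\R^n$ is
$|\nabla f|$. We call $u:\Om\to[-\infty,\infty)$ a \emph{$\Lambda$-subsolution} if
\begin{equation}\label{eq:reg}
u(x)=\lim_{r\to0}\,\esssup_{B(x,r)}u\qquad\text{for every }x\in\Om,
\end{equation}
and if for each $k\in\R$ the function $(u-k)_+$ belongs to the Newton--Sobolev space
$N^{1,p}_{\rm loc}(\Om)$ and satisfies
\begin{equation}\label{eq:cacc}
\int_\Om\eta^p\,g_{(u-k)_+}^p\,d\mu\le\Lambda^p\int_\Om(u-k)_+^p\,g_\eta^p\,d\mu
\end{equation}
for all Lipschitz functions $\eta\ge0$ with compact support in $\Om$. Classical subharmonic functions
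qualify with $p=\Lambda=2$, and a reader interested only in Theorem~\ref{thm:euclidean} may keep this
case in mind throughout. Other examples are the $\cA$-subharmonic functions of~\cite{HKM} and the
$p$-subharmonic functions on metric spaces of~\cite{BB}; see Subsection~\ref{sub:subsol}.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$, and let $X$ be a complete unbounded metric space with a doubling measure $\mu$ which
supports a $p$-Poincar\'e inequality. For each $\Lambda\ge1$ there is a constant $C$ with the
following property. Let $\Om\subset X$ be open, and let $Q\ge1$ and $R>0$ be such that
\begin{equation}\label{eq:mass}
\mu(B(y,r))\ge\Bigl(\frac rR\Bigr)^{Q}\mu(\Om)\qquad\text{for all }y\in\Om\text{ and }0<r\le R.
\end{equation}

If $u\le M<\infty$ is a $\Lambda$-subsolution in $\Om$, $x_0\in\Om$ and $-\infty<\theta<u(x_0)$, then
there is an exit curve $\gamma$ of $\Om$ from $x_0$ along which $u\ge\theta$, and for which
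\[
\ell(\gamma)\le CR\Bigl(1+\log\frac{M-\theta}{u(x_0)-\theta}\Bigr)^{1-\frac1Q}.
\]
\end{theorem}

By doubling, every bounded open set satisfies~\eqref{eq:mass} with $R=2\diam\Om$ and with $Q$
depending only on $\mu$. In $\R^n$ we may take $Q=n$ and let $R$ be the radius of a ball with the
same volume as $\Om$.

The main tool is Lemma~\ref{lem:meanvalue}, a mean value inequality in which one integrates only over
the points that can be reached from the center by a short curve inside $\{u\ge\theta\}$. It
requires no regularity of that set. We prove it by Moser's iteration~\cite{Moser}. Cutoff functions
built from a path distance are familiar from~\cite{Davies,HK}, and inner balls are used, under
geometric assumptions on the domain, in~\cite{GS}. The lemma yields an inner version of the growth
lemma of Landis~\cite{Landis}: a short curve reaches either the boundary or a new center from which
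the argument can be restarted. An alternative of this form is iterated for John curves
in~\cite[Section~4]{EGKS}.

As a first consequence, we obtain a counterpart in space of the planar length-area estimates for
harmonic measure due to Ahlfors and Beurling, for which see~\cite[Chapter~IV]{GM}.

\begin{corollary}\label{cor:harmonic}
Let $\Om\subset\R^n$, $n\ge2$, be a bounded domain with the same volume as a ball of radius $R$, and let
$x_0\in\Om$ and $L>0$. Suppose that $E\subset\partial\Om$ is a Borel set, and that no exit curve from $x_0$
of length at most $L$ ends in $E$. Then, with an absolute constant $C$, the harmonic measure of $E$
satisfies
\[
\omega(x_0,E,\Om)\le\exp\Bigl(n-n\Bigl(\frac{L}{CR}\Bigr)^{\frac n{n-1}}\Bigr).
\]
\end{corollary}

Our second application is to functions defined on the whole space. Fix $o\in X$ and put
$M(r)=\sup_{B(o,r)}u$. Fuglede~\cite{Fuglede} proved that a subharmonic function on $\R^n$ which is
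unbounded above tends to infinity along some path, and Heinonen~\cite{Heinonen} extended this to
$\cA$-subharmonic functions. In the plane much more is known. Building on work of Huber~\cite{Huber}
and Talpur~\cite{Talpur}, Lewis, Rossi and Weitsman~\cite{LRW} showed that if $M(r)/\log r\to\infty$,
then there is a path to infinity on which $u(z)/\log|z|\to\infty$ and on which $e^{-\lambda u}$ is
integrable for every $\lambda>0$. The next theorem extends the first of these results to metric
spaces, and the second to the conformally invariant case in every dimension.

\begin{theorem}\label{thm:asymptotic}
Let $X$ be as in Theorem~\ref{thm:main}, and let $u$ be a $\Lambda$-subsolution in $X$ which is
unbounded above.
\begin{enumerate}
\item[(a)] There is a path $\Gamma:[0,\infty)\to X$, parametrized by arc length, such that
$u(\Gamma(t))\to\infty$ as $t\to\infty$.
\item[(b)] If $\mu$ is Ahlfors $p$-regular and $M(r)/\log r\to\infty$ as $r\to\infty$, then $\Gamma$ can
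be chosen so that $u>0$ on $\Gamma$ and $u(\Gamma(t))/\log t\to\infty$. In particular,
$u(x)/\log d(o,x)\to\infty$ along $\Gamma$, and $\int_\Gamma e^{-\lambda u}\,ds<\infty$ for every
$\lambda>0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:qr}
Let $f:\R^n\to\R^n$, $n\ge2$, be a quasiregular mapping with an essential singularity at infinity. There
is a locally rectifiable path $\Gamma$ tending to infinity such that, for every $\lambda>0$, we have
$|f(x)|/|x|^\lambda\to\infty$ along $\Gamma$ and $\int_\Gamma|f|^{-\lambda}\,ds<\infty$.
\end{corollary}

Sections~\ref{sec:prelim} and~\ref{sec:prep} contain the background and the mean value inequality.
The upper bounds and Corollary~\ref{cor:harmonic} are proved in Section~\ref{sec:proof}, and the
results on paths to infinity in Section~\ref{sec:asymptotic}. The example which gives the lower bound
in Theorem~\ref{thm:euclidean} is in Appendix~\ref{sec:appendix}, and it can be read on its own.

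\section{Preliminaries}\label{sec:prelim}

We write $B(x,r)=\{y\in X:d(x,y)<r\}$. The Borel regular measure $\mu$ is \emph{doubling} if
$0<\mu(B(x,2r))\le C_d\,\mu(B(x,r))<\infty$ for all $x\in X$ and $r>0$. It is \emph{Ahlfors $p$-regular}
if $C_A^{-1}r^p\le\mu(B(x,r))\le C_Ar^p$ for all such $x$ and $r$. A Borel function $g\ge0$ is an
\emph{upper gradient} of $f$ if $|f(x)-f(y)|\le\int_\gamma g\,ds$ whenever $\gamma$ is a rectifiable
curve from $x$ to $y$. The \emph{$p$-Poincar\'e inequality} requires that, for some
$C_P,\lambda_P\ge1$,
\[
\frac1{\mu(B)}\int_B|f-f_B|\,d\mu\le
C_P\,r\Bigl(\frac1{\mu(B(x,\lambda_Pr))}\int_{B(x,\lambda_Pr)}g^p\,d\mu\Bigr)^{1/p}
\]
for all balls $B=B(x,r)$, all locally integrable $f$ and all upper gradients $g$ of $f$. Here $f_B$ is
the mean of $f$ over $B$.

For the spaces $N^{1,p}$ and the calculus of minimal $p$-weak upper gradients we refer to
\cite[Chapters~1 and~2]{BB} and~\cite{HKST}. We use the product and chain rules, the fact that $g_f=g_h$
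almost everywhere on any measurable set where $f-h$ is constant, and, for locally Lipschitz $f$, the
almost everywhere bound
\[
g_f(y)\le\Lip f(y):=\limsup_{z\to y}\frac{|f(z)-f(y)|}{d(z,y)}.
\]

\subsection{Standing assumptions and notation}

From now on $X$ is as in Theorem~\ref{thm:main}. Then closed bounded subsets of $X$ are compact.
Moreover, there is $C_q\ge1$ such that any $x,y\in X$ are joined by a curve of length at most
$C_q\,d(x,y)$, see~\cite[Theorem~8.3.2]{HKST}. Since $X$ is connected and unbounded, there is also a
constant $c_d<1$ with
\begin{equation}\label{eq:reverse}
\mu(B(x,r))\le c_d\,\mu(B(x,2r))\qquad\text{for all }x\in X,\ r>0,
\end{equation}
see~\cite[Section~3.1]{BB}. The notation $a\lesssim b$ means that $a\le Cb$ with $C$ depending only on
$p$, $\Lambda$ and the constants of the space. We avoid it whenever the dependence on the dimension
matters. Constant curves are allowed.

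\subsection{The Sobolev inequality}

When a ball $B=B(x,r)$ has been fixed, we write
$\|f\|_q=\bigl(\mu(B)^{-1}\int_X|f|^q\,d\mu\bigr)^{1/q}$. The normalization in the following standard
lemma is what makes our Euclidean constants independent of $n$.

\begin{lemma}\label{lem:sobolev}
There are $A\ge1$ and $\nu\ge2$ such that, with $\kappa=\nu/(\nu-1)$, every $f\in N^{1,p}(X)$ which
vanishes outside a ball $B=B(x,r)$ satisfies
\begin{equation}\label{eq:sobolev}
\|f\|_{\kappa p}\le A\Bigl(\|f\|_p+\frac r\nu\,\|g_f\|_p\Bigr).
\end{equation}
If $X=\R^n$, $n\ge2$, with Lebesgue measure and $p=2$, we may take $A=1$ and $\nu=n$.
\end{lemma}

\begin{proof}
By the Sobolev--Poincar\'e inequality~\cite[Theorem~5.1]{HaK}, there are $q>p$ and $C$ such that
$\|(f-f_B)1_B\|_q\le Cr\|g_f\|_p$. Also $|f_B|\le\|f\|_p$. Choose $\nu\ge2$ so large that
$\kappa p\le q$, and let $A=\max\{1,C\nu\}$.

In $\R^n$, the isoperimetric inequality in its functional form states that
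$\|h\|_{n/(n-1)}\le\frac rn\|\nabla h\|_1$ for $h\in W^{1,1}(\R^n)$, in our normalization. With $h=f^2$
we obtain
\[
\|f\|_{2\kappa}^2\le\frac{2r}n\|f\|_2\|\nabla f\|_2\le\Bigl(\|f\|_2+\frac rn\|\nabla f\|_2\Bigr)^2.
\qedhere
\]
\end{proof}

\subsection{Subsolutions}\label{sub:subsol}

By~\eqref{eq:reg}, a $\Lambda$-subsolution is upper semicontinuous, and so it is bounded above on compact
sets. Let us check the examples from the introduction. In both of them we put $v=(u-k)_+$.

Suppose that $u$ is $\cA$-subharmonic in an open subset of $\R^n$, where
$\cA(x,\xi)\cdot\xi\ge a|\xi|^p$ and $|\cA(x,\xi)|\le b|\xi|^{p-1}$. Then~\eqref{eq:reg} holds, and $v$ is
a quasicontinuous weak subsolution in $W^{1,p}_{\rm loc}$, see~\cite[Chapters~7 and~10]{HKM}.
Quasicontinuous Sobolev functions belong to $N^{1,p}_{\rm loc}$, with $g_v=|\nabla v|$,
see~\cite[Appendix~A]{BB}. Testing with $\eta^pv$ gives
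$a\int\eta^p|\nabla v|^p\le pb\int(\eta|\nabla v|)^{p-1}v|\nabla\eta|$, and so~\eqref{eq:cacc} holds with
$\Lambda=pb/a$. For the Laplacian this is $\Lambda=2$.

Suppose next that $u$ is $p$-subharmonic in an open subset of $X$. Then~\eqref{eq:reg} holds and $v$ is a
subminimizer of the $p$-energy, see~\cite[Chapter~9]{BB}. We may assume that $0\le\eta\le1$. The
competitor $v-\eta^pv$ has the $p$-weak upper gradient $(1-\eta^p)g_v+p\eta^{p-1}vg_\eta$, whose $p$-th
power is at most $(1-\eta^p)g_v^p+p^pv^pg_\eta^p$ by convexity. Comparing energies
gives~\eqref{eq:cacc} with $\Lambda=p$.

We will need~\eqref{eq:cacc} for powers of a truncation.

\begin{lemma}\label{lem:powers}
Let $u$ be a $\Lambda$-subsolution in $\Om$, let $\theta\in\R$, and put $v=(u-\theta)_+$. If $\beta\ge1$
and $\eta\ge0$ is Lipschitz with compact support in $\Om$, then $\eta v^\beta$, extended by zero, belongs
to $N^{1,p}(X)$, and
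\[
\int_X g_{\eta v^\beta}^p\,d\mu\le(1+\beta\Lambda)^p\int_\Om v^{\beta p}g_\eta^p\,d\mu.
\]
\end{lemma}

\begin{proof}
As $v$ is locally bounded, we have $\eta v^\beta\in N^{1,p}(X)$ and
$g_{\eta v^\beta}\le v^\beta g_\eta+\beta\eta v^{\beta-1}g_v$. By Minkowski's inequality it is enough to
show, with $s=(\beta-1)p$, that
\[
\int_\Om\eta^pv^sg_v^p\,d\mu\le\Lambda^p\int_\Om v^{s+p}g_\eta^p\,d\mu.
\]
For $s=0$ this is~\eqref{eq:cacc}. For $s>0$, inequality~\eqref{eq:cacc} at the level $\theta+t$, $t>0$,
gives
\[
\int_{\{v>t\}}\eta^pg_v^p\,d\mu\le\Lambda^p\int_{\{v>t\}}v^pg_\eta^p\,d\mu.
\]
Multiply by $st^{s-1}$ and integrate over $t\in(0,\infty)$.
\end{proof}

\subsection{The Loewner property}

The following result of Heinonen and Koskela~\cite[Theorem~5.7]{HK}, stated here in terms of functions
instead of modulus, is used only for Theorem~\ref{thm:asymptotic}(b).

\begin{proposition}\label{prop:loewner}
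Suppose that $\mu$ is Ahlfors $p$-regular. Let $E_1,E_2\subset X$ be disjoint continua with
$\dist(E_1,E_2)\le\min\{\diam E_1,\diam E_2\}$. If $w\in N^{1,p}(X)$ satisfies $w\ge1$ on $E_1$ and $w=0$
on $E_2$, then $\int_Xg_w^p\,d\mu\gtrsim1$.
\end{proposition}

\section{Preparation for the proof of Theorem~\ref{thm:main}}\label{sec:prep}

\subsection{Inner balls of closed sets}

Given a closed set $F\subset X$, a point $x\in F$ and $r>0$, we define the \emph{inner ball}
\[
D_F(x,r):=\{y\in F\,:\,\text{some curve in $F$ of length at most $r$ joins $x$ to $y$}\}.
\]
This set contains $x$, and it is compact by the Arzel\`a--Ascoli theorem. The inner distance of $F$ may be
discontinuous, so we cannot use it to build cutoff functions. The next lemma provides a substitute: if
no short curve in $F$ leaves an open set, then there is a locally Lipschitz function which detects this
and whose slope is controlled on $F$.

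\begin{lemma}\label{lem:distance}
Let $F\subset X$ be closed, $x\in F$ and $r>0$, and let $G$ be an open set containing $D_F(x,r)$. There is
a function $\rho:X\to[0,\infty)$, Lipschitz on bounded sets, such that
\begin{enumerate}
\item[(i)] $\rho\ge d(x,\cdot)$ on $X$, and $\rho\le t$ on $D_F(x,t)$ for every $t>0$;
\item[(ii)] $\Lip\rho\le C_q$ at every point of $F$;
\item[(iii)] $\{\rho\le r\}$ is a compact subset of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each positive integer $k$ let
\[
\rho_k(y):=\inf_\gamma\int_\gamma\bigl(1+k\dist(\cdot,F)\bigr)\,ds,
\]
where the infimum is over all rectifiable curves in $X$ from $x$ to $y$. Then (i) holds for $\rho_k$.
Joining $y$ to $z$ by a curve of length at most $C_qd(y,z)$, we see that
\[
|\rho_k(y)-\rho_k(z)|\le C_q\,d(y,z)\bigl(1+k\dist(y,F)+kC_q\,d(y,z)\bigr).
\]
Hence $\rho_k$ is Lipschitz on bounded sets and satisfies (ii). The set $\{\rho_k\le r\}$ is closed and
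bounded, hence compact. It remains to show that it lies in $G$ for some $k$.

If not, then for each $k$ there is a curve $\gamma_k:[0,1]\to X$ of constant speed, from $x$ to a point of
$X\setminus G$, with
\[
\ell(\gamma_k)+k\int_{\gamma_k}\dist(\cdot,F)\,ds\le r+\frac1k.
\]
If a curve starts in $F$ and passes through a point at distance $\delta$ from $F$, then the integral of
$\dist(\cdot,F)$ over it is at least $\delta^2/2$. Thus $\gamma_k$ stays within distance
$(2(r+1)/k)^{1/2}$ of $F$. A subsequence of $(\gamma_k)$ converges uniformly to a curve of length at most
$r$ which starts at $x$. Since $F$ and $X\setminus G$ are closed, this curve lies in $F$ and ends outside
$G$. This contradicts $D_F(x,r)\subset G$.
\end{proof}

\subsection{An inner mean value inequality}

Given a $\Lambda$-subsolution $u$ in $\Om$ and $\theta\in\R$, we put
\begin{equation}\label{eq:setup}
v:=(u-\theta)_+,\qquad F:=\{y\in\Om:u(y)\ge\theta\}\cup(X\setminus\Om).
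\end{equation}
The set $F$ is closed because $u$ is upper semicontinuous, and $v=0$ on $\Om\setminus F$. With $A$ and
$\nu$ from Lemma~\ref{lem:sobolev}, we also fix the constants
\begin{equation}\label{eq:constants}
H:=e^2A\bigl(1+2C_q(1+\Lambda)\bigr),\qquad\sigma:=(eH)^{-p\nu}\in(0,1).
\end{equation}

\begin{lemma}\label{lem:meanvalue}
Let $x\in F$ and $r>0$ be such that $D_F(x,r)\subset\Om$. Then
\[
v(x)\le H^\nu\Bigl(\frac1{\mu(B(x,r))}\int_{D_F(x,r)}v^p\,d\mu\Bigr)^{1/p}.
\]
\end{lemma}

\begin{proof}
Let $G$ be the open $\delta$-neighborhood of the compact set $D_F(x,r)$, with $\delta>0$ so small that
$\overline G\subset\Om$, and let $\rho$ be given by Lemma~\ref{lem:distance}. All norms below are
normalized by the ball $B=B(x,r)$. For $j\ge0$ put
\[
t_j:=\frac r2(1+\kappa^{-j}),\qquad U_j:=\{\rho<t_j\},\qquad
\eta_j:=\min\Bigl\{1,\frac{(t_j-\rho)_+}{t_j-t_{j+1}}\Bigr\}.
\]
Then $U_j\subset B\cap G$. The function $\eta_j$ is Lipschitz with compact support in $G$, equals $1$ on
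$U_{j+1}$, and vanishes outside $U_j$. Since $t_j-t_{j+1}=r\kappa^{-j}/(2\nu)$, property (ii) gives
$g_{\eta_j}\le2C_q\nu\kappa^jr^{-1}1_{U_j}$ almost everywhere on $F$. We have no such bound outside $F$,
but there $v=0$. Hence Lemma~\ref{lem:powers}, with $\beta=\kappa^j$, yields
\[
\frac r\nu\,\|g_{\eta_jv^\beta}\|_p\le2C_q(1+\Lambda)\,\kappa^{2j}\,\|v^\beta1_{U_j}\|_p.
\]
Applying~\eqref{eq:sobolev} to $\eta_jv^\beta$, we get
\[
\|v^\beta1_{U_{j+1}}\|_{\kappa p}\le e^{-2}H\kappa^{2j}\,\|v^\beta1_{U_j}\|_p.
\]
In terms of $a_j:=\|v1_{U_j}\|_{p\kappa^j}$, this says that
$a_{j+1}\le(e^{-2}H\kappa^{2j})^{\kappa^{-j}}a_j$. Each of these factors is at least $1$, and
\[
\sum_{j\ge0}\kappa^{-j}=\nu,\qquad\sum_{j\ge0}j\kappa^{-j}=\nu(\nu-1),\qquad\log\kappa\le\frac1{\nu-1}.
\]
Therefore $a_j\le(e^{-2}H)^\nu e^{2\nu}a_0=H^\nu a_0$ for all $j$.

Every $U_j$ contains the open set $U=\{\rho<r/2\}$, and $x\in U$ because $\rho(x)=0$. So,
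by~\eqref{eq:reg},
\[
v(x)\le\esssup_Uv=\lim_{j\to\infty}\|v1_U\|_{p\kappa^j}\le H^\nu a_0
\le H^\nu\Bigl(\frac1{\mu(B)}\int_Gv^p\,d\mu\Bigr)^{1/p}.
\]
The function $\rho$ no longer appears on the right. As $\delta\to0$ the sets $G$ decrease to $D_F(x,r)$,
and the claim follows by dominated convergence.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

In the next two results $u$ is a $\Lambda$-subsolution in a nonempty open set $\Om$, and $v$, $F$ and
$\sigma$ are as in~\eqref{eq:setup} and~\eqref{eq:constants}. To keep track of constants, we
replace~\eqref{eq:mass} by the assumption that, for some $Q\ge1$ and $R_*>0$,
\begin{equation}\label{eq:mass2}
\sigma\,\mu(B(y,r))\ge\Bigl(\frac r{R_*}\Bigr)^Q\mu(\Om)\qquad\text{for all }y\in\Om\text{ and }
0<r\le R_*.
\end{equation}
In particular, $0<\mu(\Om)<\infty$.

The curve is built by iterating the following lemma. It attaches to each point where $v>0$ an inner
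ball which occupies a definite amount of volume, and which either reaches the complement of $\Om$ or
contains a point where $v$ is larger by the factor $e^\nu$. The upper bound for $u$ then limits the number
of steps, while the volume of $\Om$ limits their sizes.

\begin{lemma}\label{lem:step}
Assume~\eqref{eq:mass2}, and let $y\in\Om$ satisfy $v(y)>0$. There is $r>0$ such that
\begin{equation}\label{eq:volume}
\mu(D_F(y,r)\cap\Om)\ge\Bigl(\frac r{2R_*}\Bigr)^Q\mu(\Om),
\end{equation}
and such that either $D_F(y,r)\not\subset\Om$, or else $v(y')\ge e^\nu v(y)$ for some $y'\in D_F(y,r)$.
\end{lemma}

\begin{proof}
Call a radius $r>0$ \emph{sparse} if $\mu(D_F(y,r)\cap\Om)\le\sigma\mu(B(y,r))$. Suppose that $r$ is sparse
and that $D_F(y,r)\subset\Om$. The upper semicontinuous function $v$ attains its maximum over this compact
set at some point $y'$, and Lemma~\ref{lem:meanvalue} gives
\[
v(y)\le H^\nu\sigma^{1/p}v(y')=e^{-\nu}v(y').
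\]
Thus the stated alternative holds for every sparse radius.

For all small $r$ we have $D_F(y,r)\subset\Om$ and, by upper semicontinuity, $v<e^\nu v(y)$ on $D_F(y,r)$.
So small radii are not sparse. On the other hand, $R_*$ is sparse by~\eqref{eq:mass2}. Hence there is a
sparse radius $r=2^{-k}R_*$, $k\ge0$, such that $r/2$ is not sparse. For this $r$,
\[
\mu(D_F(y,r)\cap\Om)\ge\mu(D_F(y,r/2)\cap\Om)>\sigma\mu(B(y,r/2)),
\]
and~\eqref{eq:volume} follows from~\eqref{eq:mass2}.
\end{proof}

\begin{proposition}\label{prop:main}
Assume~\eqref{eq:mass2}. If $u\le M<\infty$, $x_0\in\Om$ and $\theta<u(x_0)$, then there is an exit curve
$\gamma$ of $\Om$ from $x_0$ along which $u\ge\theta$, and for which
\[
\ell(\gamma)\le8R_*\Bigl(1+\frac1\nu\log\frac{M-\theta}{u(x_0)-\theta}\Bigr)^{1-\frac1Q}.
\]
\end{proposition}

\begin{proof}
Suppose that $x_j\in\Om$ has been chosen, with $v(x_j)>0$. Let $r_j$ be the radius given by
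Lemma~\ref{lem:step} for $y=x_j$, and put $D_j=D_F(x_j,r_j)$. If $D_j\not\subset\Om$, we stop. Otherwise we
choose $x_{j+1}\in D_j$ with $v(x_{j+1})\ge e^\nu v(x_j)$. Since $v\le M-\theta$, the process stops at an
index $N$ satisfying
\begin{equation}\label{eq:steps}
N\le\frac1\nu\log\frac{M-\theta}{u(x_0)-\theta}.
\end{equation}

The sets $D_j$ may overlap heavily, so we pass to a subchain. Let $i_0=0$. If $i_k<N$, let $i_{k+1}$ be
the largest $i\le N$ for which $D_i\cap D_{i_k}\ne\emptyset$. Then $i_{k+1}>i_k$, because
$x_{i_k+1}\in D_{i_k}\cap D_{i_k+1}$. We arrive at $i_m=N$ for some $m\le N$. By maximality, $D_{i_k}$ and
$D_{i_l}$ are disjoint whenever $l\ge k+2$, and so no point belongs to more than two of the selected
sets. Summing~\eqref{eq:volume} over them gives
\[
\sum_{k=0}^m\Bigl(\frac{r_{i_k}}{2R_*}\Bigr)^Q\le2.
\]

Since $D_{i_k}$ meets $D_{i_{k+1}}$, their centers are joined in $F$ by a curve of length at most
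$r_{i_k}+r_{i_{k+1}}$. Also, $x_N$ is joined in $F$ to a point of $X\setminus\Om$ by a curve of length at
most $r_N$. Let $\gamma$ be the concatenation of these curves, stopped when it first meets
$X\setminus\Om$. It is an exit curve from $x_0$, and $u\ge\theta$ along it because it lies in $F$. By
H\"older's inequality,
\[
\ell(\gamma)\le2\sum_{k=0}^mr_{i_k}\le2(m+1)^{1-\frac1Q}\Bigl(\sum_{k=0}^mr_{i_k}^Q\Bigr)^{\frac1Q}
\le8R_*(N+1)^{1-\frac1Q}.
\]
Now use~\eqref{eq:steps}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:reverse} and~\eqref{eq:mass} there is $C_1\ge1$, depending only on $\sigma$ and $c_d$, such that
\[
\sigma\mu(B(y,C_1R))\ge\mu(B(y,R))\ge\mu(\Om)\qquad\text{for all }y\in\Om.
\]
Put $R_*=C_1R/\sigma$. Then~\eqref{eq:mass2} holds for $C_1R\le r\le R_*$. For $r\le C_1R$ we
apply~\eqref{eq:mass} with the radius $r/C_1$ and use $\sigma\ge\sigma^Q$ to get
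\[
\sigma\mu(B(y,r))\ge\sigma\Bigl(\frac r{C_1R}\Bigr)^Q\mu(\Om)\ge\Bigl(\frac r{R_*}\Bigr)^Q\mu(\Om).
\]
Proposition~\ref{prop:main} now gives the theorem with $C=8C_1/\sigma$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:euclidean}]
For subharmonic functions in $\R^n$ we have $p=\Lambda=2$, $A=C_q=1$ and $\nu=n$. Thus $H=7e^2$ and
$\sigma=(49e^6)^{-n}$. If $\Om$ has the same volume as a ball of radius $R$, then~\eqref{eq:mass2} holds,
with equality, for $Q=n$ and $R_*=49e^6R$.

Let $u\le1$ be subharmonic in $\Om$, with $u(x_0)\ge\eps$. We take $M=1$ and $\theta=\eps/2$, so that
$(M-\theta)/(u(x_0)-\theta)\le2/\eps$. Since $\frac1n\log2\le\frac12$, Proposition~\ref{prop:main} provides
an exit curve $\gamma$ from $x_0$ such that
\begin{equation}\label{eq:euclid}
u\ge\frac\eps2\ \text{ along }\gamma,\qquad
\ell(\gamma)\le CR\Bigl(1+\frac1n\log\frac1\eps\Bigr)^{1-\frac1n},
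\end{equation}
with $C=12\cdot49e^6$. For the unit ball we have $R=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:harmonic}]
We may assume that $\omega:=\omega(x_0,E,\Om)$ is positive. Let $0<\eps<\omega$. The harmonic measure of a
Borel set equals the lower Perron solution for its characteristic function, see~\cite[Chapter~6]{AG}. So
there is a subharmonic function $u\le1$ in $\Om$ with $u(x_0)\ge\eps$ and
$\limsup_{x\to\xi}u(x)\le0$ for all $\xi\in\partial\Om\setminus E$. The curve in~\eqref{eq:euclid} must
then end in $E$, and hence its length exceeds $L$. Letting $\eps\to\omega$, we get
$L\le CR(1+\frac1n\log\frac1\omega)^{1-1/n}$, which is the claim.
\end{proof}

\section{Proof of Theorem~\ref{thm:asymptotic}}\label{sec:asymptotic}

In this section $u$ is a $\Lambda$-subsolution in all of $X$. It is bounded above on bounded sets, so a path
along which $u\to\infty$ necessarily tends to infinity and has infinite length.

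\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}(a)]
For $\theta<u(x)$, let $W(x,\theta)$ be the union of the inner balls $D_F(x,r)$, $r>0$, of the set
$F=\{u\ge\theta\}$. Call $W=W(x,\theta)$ \emph{exceptional} if $m:=\sup_Wu$ is finite. In that case choose
$y\in W$ with $u(y)-\theta\ge(m-\theta)/2$. Since $D_F(y,r)\subset W$, Lemma~\ref{lem:meanvalue} gives
\[
\mu(D_F(y,r))\ge(2H^\nu)^{-p}\mu(B(y,r))\qquad\text{for all }r>0.
\]
For $r>d(o,y)$ we have $D_F(y,r)\subset B(o,2r)\subset B(y,4r)$. Hence, for all large $r$,
\[
\mu(W\cap B(o,2r))\ge c\,\mu(B(o,2r)),\qquad\text{where }c=(2H^\nu)^{-p}C_d^{-2}.
\]
So a family of pairwise disjoint exceptional sets has at most $1/c$ members.

If there were exceptional sets with arbitrarily large $\theta$, we could choose an infinite sequence of them,
$W_i=W(y_i,\theta_i)$, with $\theta_{i+1}>\sup_{W_i}u$. These would be pairwise disjoint. Hence there is
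$\theta_*$ such that $u$ is unbounded on $W(x,\theta)$ whenever $u(x)>\theta\ge\theta_*$. Choose $x_0$ with
$u(x_0)>\theta_*$, and inductively choose $x_{k+1}\in W(x_k,\theta_*+k)$ with $u(x_{k+1})>\theta_*+k+1$. Then
$x_k$ is joined to $x_{k+1}$ by a rectifiable curve on which $u\ge\theta_*+k$. The concatenation of these
curves is the required path.
\end{proof}

For part (b) we need to reach a prescribed higher level of $u$ by a curve of controlled length.

\begin{lemma}\label{lem:climb}
Suppose that $\mu$ is Ahlfors $p$-regular. There is a constant $C_0$ such that the following holds. If
$m>0$, $u(x)\ge m$ and $\sup_{B(x,R)}u>2m$, then $x$ is joined to a point of $\{u\ge2m\}$ by a curve in
$\{u\ge m/2\}$ of length at most $C_0R$.
\end{lemma}

\begin{proof}
Let $F=\{u\ge m/2\}$, $v=(u-m/2)_+$ and $G=\{u<2m\}$. The set $G$ is open, and we may assume that $x\in G$.
By Ahlfors regularity, every open subset of a ball of radius $R$ satisfies~\eqref{eq:mass} with $Q=p$ and
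with $C_A^{2/p}R$ in place of $R$.

We first construct two continua. Apply Theorem~\ref{thm:main} in $B(x,R)\cap G$, with $M=2m$ and
$\theta=3m/4$. As $(M-\theta)/(u(x)-\theta)\le5$, we obtain an exit curve from $x$ of length at most
$a:=C_2R$, where $C_2\lesssim1$. Its image $E_1$ lies in the closed set $\{u\ge3m/4\}$, and so
$E_1\subset D_F(x,a)$. If this curve ends outside $G$, we are done. Otherwise it ends outside $B(x,R)$, and
then $E_1\subset G$ and $\diam E_1\ge R$. Next choose $y\in B(x,R)$ with $u(y)>2m$, and apply
Theorem~\ref{thm:main} in $B(y,R)$ with $\theta=2m$. This gives a continuum $E_2\subset X\setminus G$ with
$y\in E_2$ and $\diam E_2\ge R$. The pair $E_1,E_2$ satisfies the hypotheses of
Proposition~\ref{prop:loewner}.

Now let $S\ge2$, and suppose that $D_F(x,Sa)\subset G$. Take $\rho$ from Lemma~\ref{lem:distance} with
$r=Sa$, and put
\[
\eta:=\frac1{\log S}\Bigl(\log\frac{Sa}{\max\{a,\rho\}}\Bigr)_+.
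\]
This function is Lipschitz and equals $1$ on $E_1$. Its support is a compact subset of
$G\cap B(x,2Sa)$, and $v\le2m$ there. Since $\rho\ge d(x,\cdot)$, almost everywhere on $F$ we have
\[
g_\eta\le\frac{C_q}{\max\{a,d(x,\cdot)\}\log S}.
\]
Summing over dyadic annuli and using Ahlfors regularity, we get $\int_Fg_\eta^p\,d\mu\lesssim(\log S)^{1-p}$.
The function $\eta v$ is at least $m/4$ on $E_1$ and vanishes on $E_2$. By Proposition~\ref{prop:loewner} and
Lemma~\ref{lem:powers},
\[
m^p\lesssim\int_Xg_{\eta v}^p\,d\mu\lesssim\int_Xv^pg_\eta^p\,d\mu\lesssim m^p(\log S)^{1-p}.
\]
As $p>1$, this fails when $S$ is a sufficiently large constant. For that $S$ we conclude that
$D_F(x,Sa)\not\subset G$, and the lemma holds with $C_0=SC_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}(b)]
Let $s_k$ be the least positive integer with $M(s_k)>2^{k+1}$. The sequence $(s_k)$ is nondecreasing. For
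each $\delta>0$ the hypothesis gives $M(\exp(\delta2^k))>2^{k+1}$ for all large $k$, and so
$\log s_k=o(2^k)$.

Choose $x_0$ with $u(x_0)\ge1$, and let $L_0=d(o,x_0)$. Suppose that $u(x_k)\ge2^k$ and $d(o,x_k)\le L_k$.
Then $B(o,s_k)\subset B(x_k,L_k+s_k)$. By Lemma~\ref{lem:climb} there is a curve $\gamma_k$ from $x_k$ to a
point $x_{k+1}$ such that
\[
u(x_{k+1})\ge2^{k+1},\qquad u\ge2^{k-1}\text{ on }\gamma_k,\qquad\ell(\gamma_k)\le C_0(L_k+s_k).
\]
Put $L_{k+1}=L_k+\ell(\gamma_k)$ and continue. For $j\le k$ we have $L_{j+1}+s_k\le(1+C_0)(L_j+s_k)$, and
therefore
\[
\log(L_{k+1}+s_k)\le(k+1)\log(1+C_0)+\log(L_0+s_k)=o(2^k).
\]
Let $\Gamma$ be the concatenation of the curves $\gamma_k$, parametrized by arc length. If the parameter $t$
corresponds to $\gamma_k$, then $t\le L_{k+1}$ and $u(\Gamma(t))\ge2^{k-1}$. Hence
$u(\Gamma(t))/\log t\to\infty$. The remaining assertions follow because $d(o,\Gamma(t))\le L_0+t$, and
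because $e^{-\lambda u(\Gamma(t))}\le t^{-2}$ for all large $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qr}]
The function $u=\log|f|$ is $\cA$-subharmonic in $\R^n$ for an operator $\cA$ with $p=n$,
see~\cite[Chapter~14]{HKM}. Since $f$ has an essential singularity at infinity, we have
$\log\max_{|x|\le r}|f(x)|/\log r\to\infty$, see~\cite[Lemma~3.4]{Bergweiler}. Now apply
Theorem~\ref{thm:asymptotic}(b).
\end{proof}

\appendix

\section{Proof of the lower bound in Theorem~\ref{thm:euclidean}}\label{sec:appendix}

We construct a subharmonic function which is positive only in a tube around a long lattice path. It is a sum
of one function for each edge, and the negative part of the Laplacian of each term is cancelled by the next
term. To get a constant independent of $n$, it is essential that the amplitude grows only by a factor
$e^{C\sqrt n}$ from one edge to the next.

Let $\psi(t)=\cos^2t$ for $|t|<\pi/2$ and $\psi(t)=0$ otherwise. Then $\psi\in C^{1,1}(\R)$ and
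$\psi''\ge-4\psi$ almost everywhere. Put
\[
\Psi(x):=\prod_{i=1}^n\psi(x_i),\qquad s:=\sqrt{5n},\qquad b:=ne^{-\pi s/2},\qquad K:=9e^{3\pi s}.
\]
Since $n\ge2$, we have $\log K\le23\sqrt n$.

\begin{lemma}\label{lem:edge}
Let $z,z'$ be adjacent points of the lattice $2\pi\Z^n$. There is $\phi\in C^{1,1}(\R^n)$ with
$0\le\phi\le K/9$ and $\phi(z)=1$, such that $\{\phi>0\}$ is the set of points at $\ell^\infty$-distance less
than $\pi/2$ from the segment $[z,z']$, and
\[
\Delta\phi(x)\ge b\bigl(\Psi(x-z)-K\Psi(x-z')\bigr)\qquad\text{for almost every }x.
\]
\end{lemma}

\begin{proof}
By symmetry we may assume that $z=0$ and $z'=2\pi e_1$. Define
\[
\zeta(t):=\psi\bigl(\dist(t,[0,2\pi])\bigr),\qquad\chi(t):=e^{st}\zeta(t),\qquad
\phi(x):=\chi(x_1)\prod_{i=2}^n\psi(x_i).
\]
Then $0\le\phi\le e^{5\pi s/2}\le K/9$, and only the differential inequality requires proof. We have
$\Delta\phi\ge h(x_1)\prod_{i\ge2}\psi(x_i)$, where
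\[
h:=\chi''-4(n-1)\chi=e^{st}\bigl((n+4)\zeta+2s\zeta'+\zeta''\bigr).
\]
So it suffices to show that $h(t)\ge b(\psi(t)-K\psi(t-2\pi))$ almost everywhere.

For $t<2\pi$ we have $\zeta'\ge0$, $\zeta''\ge-4\zeta$ and $\zeta\ge\psi$. Hence
$h(t)\ge ne^{st}\psi(t)\ge b\psi(t)$. For $t=2\pi+y$ with $0<y<\pi/2$ we have $\psi(t)=0$, and
\begin{align*}
e^{-st}h(t)&=(n+2)\cos^2y-4s\sin y\cos y+2\sin^2y\\
&=(n+2-2s^2)\cos^2y+2(\sin y-s\cos y)^2\ge-9n\cos^2y.
\end{align*}
Thus $h(t)\ge-9ne^{5\pi s/2}\psi(t-2\pi)=-bK\psi(t-2\pi)$. For $t>5\pi/2$ both sides vanish.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:euclidean}]
Put $\tau=\frac1n\log\frac1\eps$. Every exit curve of the unit ball from $0$ has length at least $1$, so we
may assume that $\tau\ge10^5$. Let
\[
k:=\lceil2\tau^{1/n}\rceil,\qquad N:=\Bigl\lfloor\frac{\tau\sqrt n}{50}\Bigr\rfloor,\qquad
J:=N+\lceil k\sqrt n\,\rceil+1,\qquad R_0:=2\pi k\sqrt n.
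\]
Then $k\le3\tau^{1/n}\le3\sqrt\tau$ and $\tau\sqrt n/51\le N<2^n\tau\le k^n$. Also
$J-N\le2k\sqrt n\le6\sqrt{n\tau}$, and hence
\begin{equation}\label{eq:budget}
J\log K\le n\tau\Bigl(\frac{23}{50}+\frac{138}{\sqrt\tau}\Bigr)\le n\tau=\log\frac1\eps.
\end{equation}

There is a lattice path which starts at $0$, visits each point of $2\pi\{0,\dots,k-1\}^n$ exactly once, and has
nondecreasing last coordinate. It is obtained by induction on $n$, by running through the
$(n-1)$-dimensional path alternately forwards and backwards in successive layers. Let $z_0=0,z_1,\dots,z_N$ be
its first $N+1$ vertices, and put $z_j=z_N+2\pi(j-N)e_n$ for $N<j\le J$. The points $z_0,\dots,z_J$ are
distinct. For $0\le j<J$, let $\phi_j$ be the function given by Lemma~\ref{lem:edge} for $z=z_j$ and
$z'=z_{j+1}$, and let $T_j=\{\phi_j>0\}$. Lattice edges without a common vertex are at
$\ell^\infty$-distance at least $2\pi$, so
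\begin{equation}\label{eq:separated}
\dist(T_i,T_j)\ge\pi\qquad\text{whenever }|i-j|\ge2.
\end{equation}
Similarly, $0\notin\overline{T_j}$ for $j\ge1$.

Let $w=\sum_{j=0}^{J-1}K^j\phi_j$. Then $w(0)=1$, and $0\le w<K^J\le1/\eps$ by~\eqref{eq:budget}. The lower
bounds for the Laplacians telescope, and give
\[
\Delta w(x)\ge b\bigl(\Psi(x)-K^J\Psi(x-z_J)\bigr)\qquad\text{for almost every }x.
\]
The last coordinate of $z_J$ is at least $R_0+2\pi$, so $\Psi(x-z_J)=0$ on $B(0,R_0)$. Since
$w\in C^{1,1}$, it is subharmonic in this ball. Hence $u(x):=\eps\,w(R_0x)$ is admissible
in~\eqref{eq:fn}.

Let $\gamma$ be an exit curve of $B(0,R_0)$ from $0$ along which $w>0$. The sets
$\overline{T_0},\dots,\overline{T_{N-1}}$ are compact subsets of $(-2\pi k,2\pi k)^n\subset B(0,R_0)$, so
$\gamma([0,1))$ meets $T_i$ for some $i\ge N$. For $0\le j\le N$, let $t_j$ be the first time at which $\gamma$
meets $\bigcup_{i\ge j}\overline{T_i}$. Then $0=t_0<t_1\le\dots\le t_N<1$. For $j\ge1$ we have
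$\gamma([0,t_j))\subset\bigcup_{i<j}T_i$, and so $\gamma(t_j)\in\overline{T_i}\cap\overline{T_l}$ for some
$i<j\le l$. By~\eqref{eq:separated} this forces $l=j$. Thus $\gamma(t_j)\in\overline{T_j}$ for all
$0\le j\le N$, and another application of~\eqref{eq:separated} gives
$\ell(\gamma)\ge\pi\lfloor N/2\rfloor\ge\pi N/3$. Rescaling to the unit ball, we conclude that
\[
f_n(\eps)\ge\frac{\pi N}{3R_0}=\frac N{6k\sqrt n}\ge\frac\tau{306\,k}\ge\frac{\tau^{1-1/n}}{918}.
\]
As $\tau\ge(1+\tau)/2$, the proof of Theorem~\ref{thm:euclidean} is complete.
\end{proof}

\end{document}
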